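# On the geometric origin of the quantum representations of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum representations of mapping class groups attached to a simple Lie algebra are of geometric origin, in every genus and at every level: they are direct summands of the cohomology of families of smooth projective varieties. This was known in genus zero. More precisely, we show that they occur in the homology of finite coverings of configuration spaces of the surface.

**Contents**

1. Introduction
2. Homological representations
3. Quantum representations and nets
4. Proof that the space of nets is homological
5. TQFT and the space of nets

## 1 Introduction

A modular category determines representations of all mapping class groups at once. Behind this construction lies the presentation of the duality groupoid conjectured by Moore and Seiberg [MS] and established by Funar and Gelca [FG] and by Bakalov and Kirillov [BK1]. As Funar and Gelca point out, this groupoid is a topological counterpart of Grothendieck's Teichmüller tower, so its representations are local systems on the moduli spaces of curves. The presentation explains how to assemble these local systems, but not whether they come from algebraic geometry. One expects them to occur in the cohomology of families of varieties, in line with Simpson's conjecture on rigid local systems [Si]; see [Li, Go]. We prove this for the modular categories of the Wess–Zumino–Witten models.

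In genus zero the result is known. It grew out of the work of Lawrence [Law] and of Schechtman and Varchenko [SV], and was given a precise form by Ramadas [Ram], Belkale [Be] and others; see [BFM]. In higher genus Godfard [Go] proved that the quantum representations carry variations of Hodge structure. His argument uses rigidity and does not produce a family of varieties.

Geometric models in higher genus exist for *non-semisimple* theories. Bezrukavnikov, Finkelberg and Schechtman [BFS] built one from sheaves on configuration spaces. For $\mathfrak{sl}_2$, De Renzi and Martel [DM] realized Lyubashenko's representations in the Heisenberg homology of [BPS]. The passage from these to the usual quantum representations is not formal. Already on the torus, the usual representation appears in the center of the small quantum group tensored with a two-dimensional one [Ke, FGST]. To our knowledge the problem was open in genus at least two, even for $\mathfrak{sl}_2$.

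The proof has three steps. We start from the space of string nets colored by the Borel part of the small quantum group, and show that it is a subquotient of the twisted homology of configuration spaces. We then use the skein algebra to find a subquotient $V\otimes U$ of this space, where $V$ is the quantum representation and $U$ is unknown. Finally we prove that separating Dehn twists act on $U$ by scalars. The theorems of Johnson and of Bass, Milnor and Serre then force $U$ to come from the symplectic group, and it can be cancelled.

Some of the tools are borrowed. String nets and their Hopf algebraic description come from [Ki, BBJ, MV, MSWY]. The cycles of Section 4 are a version of the screening contours of [FW]. The quotient taken in Section 5 is the one used to semisimplify a tensor category [EO]. The proof depends on the quantum group, and it does not settle the question for an arbitrary modular category.

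## 2 Homological representations

### 2.1 Algebraic definitions

Vector spaces are complex and representations are finite dimensional. Let $\Sigma$ be a compact connected oriented surface with nonempty boundary, and let $\Sigma^\circ$ be its interior. Diffeomorphisms are the identity near the boundary. We write $\mathcal M(\Sigma)$ for the mapping class group, and $\mathcal M_N(\Sigma)$ for its version fixing $N$ interior points.

Let $F_N(Y)$ be the space of ordered configurations of $N$ distinct points of $Y$. A representation $L$ of $\mathcal M_N(\Sigma)$ is the same thing as a local system on $F_N(\Sigma^\circ)$ which is equivariant under diffeomorphisms. We call $L$ *finite* if the representation has finite image. The Borel–Moore homology $H^{BM}_*(F_N(\Sigma^\circ);L)$ is a representation of $\mathcal M(\Sigma)$.

**Definition 2.1** *A representation of a finite index subgroup of $\mathcal M(\Sigma)$ is homological if, on some smaller subgroup of finite index, each of its composition factors occurs in $H^{BM}_*(F_N(\Sigma^\circ);L)$ for some $N\geq0$ and some finite $L$.*

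For instance $H^1(\Sigma)=H_1^{BM}(\Sigma^\circ)$ is homological.

**Lemma 2.2**

a) *Subquotients, extensions and tensor products of homological representations are homological.*

b) *Let $Y$ be either $\Sigma^\circ$ or the complement in $\Sigma$ of a closed boundary interval. Let $L$ be finite, extended to $F_N(Y)$, and let $\Sigma'\subset\Sigma^\circ$ be a compact connected subsurface. Then $H^{BM}_*(F_N(Y);L)$ is a homological representation of $\mathcal M(\Sigma')$. In particular, homological representations restrict to homological representations of subsurfaces.*

*Proof:* Suppose a space has a finite invariant stratification. By the long exact sequences, each composition factor of its Borel–Moore homology occurs in that of a stratum.

In a) only tensor products need an argument. Apply the Künneth formula, and stratify $F_N(\Sigma^\circ)\times F_{N'}(\Sigma^\circ)$ by the coincidences between the two configurations. Each stratum is a configuration space, and $L\boxtimes L'$ is finite on it.

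For b), stratify according to which points lie in the interior of $\Sigma'$. The strata are products $F_a(\Sigma'^\circ)\times F_b(Y\setminus\Sigma'^\circ)$. The Leray spectral sequence reduces us to the homology of the first factor with coefficients in $H^{BM}_*(F_b(Y\setminus\Sigma'^\circ);L)$. The group $\mathcal M_a(\Sigma')$ acts trivially on the second factor, which has finitely many components, and through a finite group on each stalk of $L$. So these coefficients are finite. $\Box$

### 2.2 The geometric point of view

**Definition 2.3** *A local system on a smooth complex variety $S$ is of geometric origin if, on some dense Zariski open set $S_0$, it is a direct summand of $\bigoplus_iR^i\pi_*\mathbb C$ for a smooth projective morphism $\pi:\mathcal Y\to S_0$.*

The property can be checked after a finite étale base change $f$, since $E$ is a summand of $f_*f^*E$.

Suppose $\Sigma$ has genus $g$ and $n$ boundary components, with $2g-2+n>0$. Then $\mathcal M(\Sigma)$ is the fundamental group of the moduli space $\mathcal S_{g,n}$ of curves with $n$ marked points and a nonzero tangent vector at each of them. A representation of a finite index subgroup is a local system on a finite étale covering of $\mathcal S_{g,n}$.

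**Lemma 2.4** *A semisimple homological representation is of geometric origin.*

*Proof:* The configuration spaces of the punctured curves form an algebraic family over $\mathcal S_{g,n}$ whose total space has fundamental group $\mathcal M_N(\Sigma)$. A finite $L$ becomes trivial on a finite covering of this space, and the covering is algebraic by the Riemann existence theorem. By Poincaré duality, the composition factors in Definition 2.1 therefore occur in the cohomology of a smooth quasi-projective family.

Over a dense open subset of the base, this family has a smooth projective compactification by a relative simple normal crossing divisor. By the weight spectral sequence, each composition factor occurs in the cohomology of one of the closed strata. These are smooth projective families, so their cohomology is semisimple [De]. Each factor is thus a direct summand, and we take the disjoint union of the families. $\Box$

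## 3 Quantum representations and nets

### 3.1 Main results

Fix a complex simple Lie algebra $\mathfrak g$ and a level $k\geq1$. Let $\mathcal C=\mathcal C(\mathfrak g,k)$ be the associated modular category [BK2], whose definition is recalled below. The Reshetikhin–Turaev construction [Tu] attaches a vector space $V(\Sigma,\underline c)$ to a surface whose boundary components are colored by simple objects of $\mathcal C$. It is a unitary representation [We] of a central extension $\widetilde{\mathcal M}(\Sigma)$ of $\mathcal M(\Sigma)$ by $\mathbb Z$, and $\mathbb Z$ acts by roots of unity.

By Selberg's lemma the image has a torsion-free subgroup of finite index. Hence $V(\Sigma,\underline c)$ is a linear representation of a finite index subgroup of $\mathcal M(\Sigma)$. Any two such choices agree on a smaller subgroup of finite index.

**Theorem 3.1** *For every $\mathfrak g$ and $k$, every surface $\Sigma$ with nonempty boundary and every coloring $\underline c$, the representation $V(\Sigma,\underline c)$ is homological.*

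**Theorem 3.2** *For every $\mathfrak g$ and $k$, all $g,n\geq0$ with $2g-2+n>0$, and every coloring $\underline c$, the local system defined by $V(\Sigma,\underline c)$ on a finite étale covering of $\mathcal S_{g,n}$ is of geometric origin.*

Both properties pass to Galois conjugates. They also pass to the $SO(3)$ representations, which differ from $SU(2)$ representations by a tensor factor with finite image. Through the comparison theorems of [Fi, AU, Las], Theorem 3.2 applies to the monodromy of the WZW and Hitchin connections.

### 3.2 The quantum group and its Borel part

Let $Q\subset P$ be the root and weight lattices, $\alpha_i$ the simple roots, and $\rho$ half the sum of the positive roots. Normalize the invariant form so that short roots have square length $2$ and long roots have square length $2m$. Put
$$\ell=m(k+h^\vee),\qquad q^x=e^{\pi ix/\ell},\qquad \ell_\beta=2\ell/(\beta,\beta).$$

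Let $\mathcal R$ be the ribbon category of finite dimensional weight modules over Lusztig's quantum group at $q$ [Lu1, Lu2], and let $\mathcal T\subset\mathcal R$ be the subcategory of tilting modules. A morphism $f$ is negligible if every composite $f'f$ which is an endomorphism has quantum trace zero. The category $\mathcal C$ is the quotient of $\mathcal T$ by its negligible morphisms.

Choose $r$ so that $q^{(\mu,\nu)}$ descends to $A=P/rP$. Put $G=\mathrm{Hom}(A,\mathbb C^*)$, and let $K_\mu\in G$ be the character $\nu\mapsto q^{(\mu,\nu)}$.

The generators $E_i$, without divided powers, generate a finite dimensional $Q$-graded algebra $\mathfrak u$. Its top component is one-dimensional, of degree $\tau=\sum_{\beta>0}(\ell_\beta-1)\beta$. We consider the Hopf algebra
$$H=\mathfrak u\rtimes\mathbb C[G],\qquad aE_ia^{-1}=a(\alpha_i)E_i\quad(a\in G),\qquad \Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i.$$
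We write $\Delta h=h_1\otimes h_2$.

The element $p=K_{-2\rho}$ satisfies $S^2(h)=php^{-1}$. It makes the category of finite dimensional $H$-modules pivotal, the two evaluations being $\xi\otimes x\mapsto\xi(x)$ and $x\otimes\xi\mapsto\xi(px)$. Since $\tau+2\rho$ is $\ell$ times a sum of coroots,
$$K_\tau^2=p^2.\tag{1}$$

Let $\mathcal Z$ be the Drinfeld center of this category. Its objects are $H$-modules $Z$ with a half-braiding $c_{Z,X}:Z\otimes X\to X\otimes Z$.

Up to the flip and the factor $q^{(\cdot,\cdot)}$, the braiding $Z\otimes X\to X\otimes Z$ of $\mathcal R$ is a product over the positive roots of polynomials of degree less than $\ell_\beta$ in $F_\beta\otimes E_\beta$. It acts on $X$ through $H$ only, so it makes sense for every $H$-module $X$. Restriction to $H$ therefore lifts to a braided pivotal functor $\mathcal R\to\mathcal Z$. Looking at the terms of degree one in the half-braiding, one sees that a morphism of $\mathcal Z$ between objects of $\mathcal R$ commutes with the $F_i$ as well as the $E_i$.

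### 3.3 The space $\mathcal N_g$

Let $\Sigma_g$ be the surface of genus $g$ with one boundary component. We draw it as a rectangle with $g$ pairs of interlaced bands attached to its top side. The bottom side is a closed interval $I$.

**Definition 3.3** *A net is an oriented graph with rectangular coupons, embedded in $\Sigma_g$ and meeting the boundary only in endpoints interior to $I$, with the following data:*

1. *an $H$-module on each edge;*
2. *on each coupon, an $H$-linear map from the product of the edges entering at its bottom to the product of those leaving at its top;*
3. *a state $x\in X_1\otimes\cdots\otimes X_s$, where $X_j$ is the color at the $j$-th endpoint if the edge leaves $I$ there, and its dual otherwise.*

*The space $\mathcal N_g$ is spanned by nets, modulo isotopy, linearity in the state, and the relations of the pivotal category inside disks. In addition, a part of a net contained in a collar of $I$ and representing a morphism $f$ may be erased, the state $x$ being replaced by $f(x)$.*

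The group $\mathcal M(\Sigma_g)$ acts linearly on $\mathcal N_g$.

Call a net *standard* if it consists of one arc through each band $e$, oriented from right to left and colored by some $X_e$, with a state which is a product of vectors $x_e\in X_e$ and $\xi_e\in X_e^*$. It determines matrix coefficients $\phi_e\in H^*$, given by $\phi_e(h)=\xi_e(hx_e)$.

**Lemma 3.4** *Sending a standard net to $\bigotimes_e\phi_e$ defines an isomorphism $\mathcal N_g\cong(H^*)^{\otimes2g}$.*

*Proof:* This is the usual cutting argument; compare [BBJ]. Cut a net along the cocores of the bands, and let $X_e$ be the product of the colors crossing the $e$-th cocore. What remains is a planar diagram. Apply it to the state and take matrix coefficients.

Moving a coupon or a turning point across a cocore does not change the result, because $\xi(hf(x))=(f^*\xi)(hx)$ for $H$-linear $f$. The result is thus invariant under isotopy. The other relations can be moved away from the cocores, so the map is defined on $\mathcal N_g$.

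The same procedure writes any net as a combination of standard nets. Sliding the maps $h\mapsto hx_e$ along the bands, we can arrange that $X_e=H$ and $x_e=1$. Hence the map is bijective. $\Box$

The lemma holds for any finite dimensional pivotal Hopf algebra. Let $V_g$ be the quantum representation of $\Sigma_g$ with trivial boundary color. The main results will follow from the next two theorems.

**Theorem 3.5** *The representation $\mathcal N_g$ is homological.*

**Theorem 3.6** *For $g\geq3$ there is a nonzero algebraic representation $U_0$ of $Sp_{2g}(\mathbb C)$ such that, on a finite index subgroup of $\mathcal M(\Sigma_g)$, the representation $V_g\otimes U_0$ is a subquotient of $\mathcal N_g$.*

They are proved in Sections 4 and 5 respectively.

## 4 Proof that the space of nets is homological

### 4.1 A finite local system

We use nets for the Hopf subalgebra $H_0=\mathbb C[G]$, with the same pivotal element $p$. Its modules are the $A$-graded vector spaces. Let $\mathcal N_g^0\cong\mathbb C[A^{2g}]$ be the corresponding space of nets. Give the $H_0$-module $\mathsf E=\bigoplus_i\mathbb CE_i$ the half-braiding
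$$E_i\otimes x\longmapsto K_{\alpha_i}x\otimes E_i.\tag{2}$$

Let $z=(z_1,\dots,z_N)$ be a configuration of interior points, each with a tangent direction. An *anchored net* is an $H_0$-net in which one edge colored by $\mathsf E$ starts at each $z_j$ in the given direction, and which otherwise avoids $z$.

Let $L_z$ be the span of the anchored nets, modulo the relations of Definition 3.3 away from $z$ and one further relation. An edge may be pushed across $z_j$, and its new crossing with the edge starting there is evaluated by (2).

Call an anchored net *monomial* if the edge starting at each $z_j$ is projected on a single line $\mathbb CE_{i_j}$, all other edges are colored by one-dimensional modules $\mathbb C_\mu$, and the other coupons and the state are the canonical ones.

**Lemma 4.1** *The spaces $L_z$ form a finite equivariant local system $L$ on $F_N(\Sigma_g^\circ)$. Each $L_z$ has a basis indexed by the sequences $(i_1,\dots,i_N)$ and the elements of $A^{2g}$. Every monomial net is a basis vector multiplied by an $r$-th root of unity.*

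*Proof:* Choose disjoint paths from the left part of $I$ to the points $z_j$, arriving in the given directions. Given an anchored net, move its endpoints to the right part of $I$. Add the paths as edges colored by $\mathsf E$, and evaluate their crossings with the net by (2). Since (2) is natural and multiplicative, this respects all the relations. We obtain a map
$$L_z\longrightarrow\mathrm{Hom}(\mathsf E^{\otimes N},\mathcal N_g^0).$$

The target has a basis indexed as in the statement. A monomial net is sent to a multiple of the basis vector given by its labels $i_j$ and by the total weights crossing the bands once the paths have been added. The multiple comes from crossings and from $p$, so it is an $r$-th root of unity.

Conversely, we can clear the paths by pushing edges across the points $z_j$. We then bend the anchored edges back along the paths to $I$, and put the rest of the net in standard form. This shows that $L_z$ is spanned by one monomial net for each basis vector. The map is therefore an isomorphism.

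Rotating the direction at $z_j$ through a full turn makes the anchored edge spiral once around $z_j$. Consider the clockwise spiral. Pushing it across $z_j$ produces a curl, namely the right partial trace of (2). On $E_i$ its value is
$$q^{(\alpha_i,\alpha_i)}p(\alpha_i)=q^{(\alpha_i,\alpha_i)-(2\rho,\alpha_i)}=1.$$
So $L_z$ does not depend on the directions, and it is a representation of $\mathcal M_N(\Sigma_g)$. This group permutes the classes of monomial nets, which form a finite spanning set. Hence it acts through a finite group. $\Box$

### 4.2 The cycle of a net

Put $Y=\Sigma_g\setminus I$. Let $\Gamma$ be an $H$-net. Shrinking its coupons to vertices gives a graph $|\Gamma|$ which is closed in $Y$. Then $F_N(|\Gamma|)$ is a closed stratified subset of $F_N(Y)$, of dimension at most $N$.

The $N$-dimensional strata consist of the configurations which avoid the vertices. We orient them by the orientations of the edges, taken in the order $z_1,\dots,z_N$. For such a configuration define $s_\Gamma(z)\in L_z$ as follows. Restrict the colors of $\Gamma$ to $H_0$. If $z_j$ lies on an edge colored by $X$, push this edge slightly to its right, and join $z_j$ to it through the coupon $\mathsf E\otimes X\to X$ given by the action of the $E_i$. This defines a flat section of $L$ on each $N$-dimensional stratum.

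**Proposition 4.2** *The chain $s_\Gamma$ is a Borel–Moore cycle.*

*Proof:* When two points collide, or a point reaches $I$, the configuration leaves every compact subset of $F_N(Y)$. These degenerations contribute no boundary. The only strata of dimension $N-1$ are those on which exactly one point $z_j$ lies at a vertex.

Let the coupon at this vertex be $f:X_1\otimes\cdots\otimes X_a\to X'_1\otimes\cdots\otimes X'_b$. The adjacent strata correspond to the edges at the coupon, and entering and leaving edges contribute with opposite signs. To compare their coefficients, move $z_j$ to the left of the coupon within a small disk. By (2), the coefficient of the $t$-th edge becomes the insertion of
$$K_{\alpha_i}\otimes\cdots\otimes K_{\alpha_i}\otimes E_i\otimes1\otimes\cdots\otimes1,$$
with $E_i$ in position $t$. The sum over $t$ is the action of $E_i$ on the tensor product. The total coefficient is therefore given by $fE_i-E_if$, which vanishes because $f$ is $H$-linear. $\Box$

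We obtain classes $[\Gamma]_N\in H_N^{BM}(F_N(Y);L)$. The construction commutes with diffeomorphisms, and isotopic nets have the same class.

### 4.3 Recovering a net from its cycles

We now prove Theorem 3.5. Choose integers $N_e\geq0$, one for each band, with sum $N$. Across the band $e$ place $N_e$ disjoint strips parallel to its cocore. The resulting strips $B_1,\dots,B_N$ are open in $Y$ and homeomorphic to $[0,1]\times\mathbb R$. Their product $B$ is a contractible open subset of $F_N(Y)$. Fix $z\in B$. Restriction gives a map
$$\partial:H_N^{BM}(F_N(Y);L)\longrightarrow H_N^{BM}(B;L)\cong L_z.$$

If $\Gamma$ is transverse to the arcs $[0,1]\times\{0\}$, then $\partial[\Gamma]_N$ is the signed sum of the vectors $s_\Gamma(z')$, transported to $z$. Here $z'$ ranges over the choices of one intersection point on each arc.

Every relation of Definition 3.3 can be isotoped away from the strips. It then holds term by term in this sum, since restriction to $H_0$ is a pivotal functor. Thus $\Gamma\mapsto\partial[\Gamma]_N$ factors through $\mathcal N_g$.

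Let us evaluate this map on a standard net. Denote by $1_\mu\in H_0$ the idempotent of $\mu\in A$. For a word $\mathbf i$ in the simple roots, denote by $E_{\mathbf i}$ the corresponding product of generators. Each arc meets the net once, and decomposing the colors into weight spaces gives
$$\partial[\Gamma]_N=\sum_{(\mathbf i_e),(\mu_e)}\ \prod_e\phi_e(E_{\mathbf i_e}1_{\mu_e})\;b_{(\mathbf i_e),(\mu_e)}.\tag{3}$$
Here $\mathbf i_e$ has length $N_e$, and $b_{(\mathbf i_e),(\mu_e)}$ is the monomial net with these labels whose $e$-th arc starts with weight $\mu_e$. By Lemma 4.1 these monomial nets are linearly independent.

The elements $E_{\mathbf i}1_\mu$ span $H$, and they vanish when $\mathbf i$ is long. So there is an $N_0$ such that the maps (3) with $N\leq N_0$ separate the points of $(H^*)^{\otimes2g}\cong\mathcal N_g$.

Consequently, a linear combination of nets whose classes vanish for all $N\leq N_0$ is zero in $\mathcal N_g$. This exhibits $\mathcal N_g$ as a quotient of the subrepresentation of
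$$\bigoplus_{N\leq N_0}H_N^{BM}(F_N(Y);L)$$
spanned by the classes of nets. We conclude by Lemma 2.2, taking for $\Sigma'$ the complement of a collar. $\Box$

## 5 TQFT and the space of nets

### 5.1 The space of nets as an object of the center

The algebra $H$ acts on $\mathcal N_g$ through the states. Given an $H$-module $X$, we can add to a net an arc colored by $X$ which starts at the right end of $I$, follows the rest of the boundary, and stops at the left end of $I$. This gives an $H$-linear map
$$\beta_X:X^*\otimes\mathcal N_g\otimes X\longrightarrow\mathcal N_g,$$
or equivalently a map $\mathcal N_g\otimes X\to X\otimes\mathcal N_g$. It is natural in $X$ because coupons slide along the arc. It is multiplicative because parallel arcs can be fused. Thus it is a half-braiding, and $\mathcal N_g$ is an object of $\mathcal Z$.

For $Z\in\mathcal Z$ and $X\in\mathcal T$, let $\theta_Z$ and $\omega^X_Z$ be the left partial traces of $c_{Z,Z}$ and of $c_{Z,X}c_{X,Z}$. Both are natural endomorphisms of the identity functor of $\mathcal Z$.

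A diagram of a $\mathcal T$-colored ribbon graph in $\Sigma_g\times[0,1]$ can be laid on top of a net. We evaluate each crossing by the half-braiding of the upper strand. Since $\mathcal T\to\mathcal Z$ is braided and pivotal, this defines an action of the skein algebra $\mathrm{Sk}_{\mathcal T}(\Sigma_g)$ on $\mathcal N_g$, equivariant under $\mathcal M(\Sigma_g)$.

**Lemma 5.1**

a) *The group $\mathcal M(\Sigma_g)$ and the skein algebra act by morphisms of $\mathcal Z$. More generally, a $\mathcal T$-colored graph with one end colored by $X$ on the left part of $I$ defines a morphism $X\otimes\mathcal N_g\to\mathcal N_g$ of $\mathcal Z$.*

b) *Juxtaposition is an isomorphism $\mathcal N_h\otimes\mathcal N_{g-h}\to\mathcal N_g$ in $\mathcal Z$.*

c) *Let $\gamma_h$ be the curve surrounding the first $h$ handles. Colored by $X$ and suitably oriented, it acts by $\omega^X_{\mathcal N_h}\otimes1$. One of the two Dehn twists along it acts by $\theta_{\mathcal N_h}\otimes1$.*

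*Proof:* The arc defining the half-braiding is fixed by diffeomorphisms and is disjoint from closed graphs. If the graph has an end, adding the arc before or after the graph gives diagrams which differ by a second Reidemeister move under that end. This proves a).

The map in b) is bijective by Lemma 3.4. It respects the half-braidings, because the boundary arc can be pulled down to $I$ between the two groups of handles.

For c) we may now assume $h=g$. Every vector is represented by a net with a single edge leaving $I$, colored by some $X'$. Varying the state gives an $H$-linear map $\iota:X'\to\mathcal N_g$. The loop $\gamma_g$ crosses over this edge and then follows the boundary. These two parts contribute $c_{X,\mathcal N_g}$ and $c_{\mathcal N_g,X}$, and closing the loop gives $\omega^X$.

The twist makes the edge follow the boundary once before it enters the net. Pulling its turning point down to $I$ gives the left partial trace of $c_{\mathcal N_g,X'}(\iota\otimes1)$. By naturality this is $\theta_{\mathcal N_g}\iota$. $\Box$

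### 5.2 A one-dimensional summand

We identify $\mathcal N_1$ with the space of bilinear forms on $H$. The standard net with state $\xi\otimes\xi'\otimes x\otimes x'$ corresponds to $F(u,w)=\xi(ux)\xi'(wx')$. The action of $H$ is
$$(hF)(u,w)=F\big(S(h_1)uh_3,\ S(h_2)wh_4\big).\tag{4}$$

A boundary arc colored by $Z$ runs along both sides of each band, so it replaces each color $X$ by $Z^*\otimes X\otimes Z$. Between consecutive feet of the bands it makes three turns, each contributing $\sum e_j\otimes e^j$, where $e_j$ is a basis of $Z$. If the states at its ends are $\zeta\in Z^*$ and $z\in Z$, the two bands have matrix coefficients
$$\zeta(u_3e_l)\,\xi(u_2x)\,e^j(S(u_1)pe_i)\qquad\text{and}\qquad e^i(w_3z)\,\xi'(w_2x')\,e^l(S(w_1)pe_j).$$
Summing their product over $i,j,l$, we get
$$\beta_Z(\zeta\otimes F\otimes z)(u,w)=\zeta\big(u_3S(w_1)\,p\,S(u_1)\,p\,w_3z\big)\,F(u_2,w_2).\tag{5}$$

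Let $\psi$ be the character of $H$ of weight $-\tau$. Let $D\in\mathcal Z$ be the line on which $H$ acts by $\psi$, with half-braiding $d\otimes x\mapsto K_\tau x\otimes d$. On a vector of weight $\mu$ in an object of $\mathcal R$, the double braiding with $D$ is $q^{(\tau,\mu)}q^{-(\tau,\mu)}=1$. So $D$ centralizes $\mathcal R$.

**Proposition 5.2** *The object $D$ is a direct summand of $\mathcal N_1$.*

*Proof:* Let $E_{\rm top}$ span the top component of $\mathfrak u$. The element $\Lambda=1_0E_{\rm top}$ satisfies $h\Lambda=\varepsilon(h)\Lambda$ and $\Lambda h=\psi(h)\Lambda$.

Let $\lambda\in H^*$ vanish in degrees other than $\tau$, with $\lambda(E_{\rm top}a)=\delta_{a,1}$ for $a\in G$. Then $\lambda(\Lambda)\neq0$ and
$$\lambda(u_2)\,u_1\otimes u_3=\lambda(u)\,K_\tau\otimes1.\tag{6}$$
So $\Lambda$ is a left integral and $\lambda$ is a right integral. Radford's formulas [Rad, Theorem 3] read
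$$\lambda(uh)=\psi(h_1)\,\lambda(S^2(h_2)u),\qquad \Lambda_2\otimes\Lambda_1=\Lambda_1\otimes S^2(\Lambda_2)K_\tau.\tag{7}$$
One checks on generators that $K_\tau\psi(h_1)h_2=h_1\psi(h_2)K_\tau$. Hence
$$S(h_1)K_\tau\psi(h_2)h_3=\psi(h)K_\tau.\tag{8}$$

Consider the vector $v(u,w)=\lambda(u)\psi(w)$. By (4) and the first formula of (7),
$$(hv)(u,w)=\lambda\big(S^2(h_2)S(h_1)u\big)\,\psi(h_3)\psi(w)=\psi(h)\,v(u,w).$$
By (5), (6), (1) and (8),
$$\beta_Z(\zeta\otimes v\otimes z)(u,w)=\lambda(u)\,\zeta\big(S(w_1)K_\tau\psi(w_2)w_3z\big)=\zeta(K_\tau z)\,v(u,w).$$
Thus $v$ defines a morphism $D\to\mathcal N_1$.

Next consider the linear form $v^*(F)=F(\Lambda,K_\tau)$. By (4) and (8), $v^*(hF)=\psi(h)v^*(F)$. The second formula of (7), together with (1), gives
$$\Lambda_3K_\tau^{-1}pS(\Lambda_1)pK_\tau\otimes\Lambda_2=\Lambda_2\,p^{-1}S^3(\Lambda_3)\,pK_\tau\otimes\Lambda_1=K_\tau\otimes\Lambda.$$
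By (5), $v^*$ is therefore a morphism $\mathcal N_1\to D$. Finally $v^*(v)=\lambda(\Lambda)\psi(K_\tau)\neq0$. $\Box$

By Lemma 5.1 b), $D^{\otimes g}$ is a summand of $\mathcal N_g$. Define
$$M=\mathrm{Hom}_{\mathcal Z}(D^{\otimes g},\mathcal N_g)\big/\{x:\ yx=0\text{ for all }y\in\mathrm{Hom}_{\mathcal Z}(\mathcal N_g,D^{\otimes g})\}.$$
This is a nonzero subquotient of $\mathcal N_g$ on which $\mathrm{End}_{\mathcal Z}(\mathcal N_g)$ acts. In particular, it carries actions of the mapping class group and of the skein algebra.

### 5.3 The action of the skein algebra

We need to know that negligible morphisms remain negligible in $\mathcal Z$.

**Lemma 5.3** *Let $f:\mathbb C\to X$ be a negligible morphism of $\mathcal T$. Then $f'f=0$ for every morphism $f':X\to\mathbb C$ of $\mathcal Z$.*

*Proof:* Let $X^0\subset X^*$ be the subspace killed by all $E_i$ and $F_i$. It is stable under the divided powers, by the commutation relations and the higher Serre relations [Lu2, 7.1.7]. The action on $X^0$ factors through the quantum Frobenius homomorphism. The target of that homomorphism is a quasi-classical quantum group, whose finite dimensional weight modules are completely reducible [Lu2, Chapters 33 and 35].

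The form $f'$ belongs to $X^0$, and evaluation at $f(1)$ is an invariant linear form on $X^0$. If $f'f\neq0$, complete reducibility provides an invariant vector of $X^0$ on which this form is nonzero. That vector is a morphism $f'':X\to\mathbb C$ of $\mathcal T$ with $f''f\neq0$, which contradicts the negligibility of $f$. $\Box$

We also use the standard description of the skein algebra of a modular category (see [Tu, AS]):
$$\mathrm{Sk}_{\mathcal C}(\Sigma_g)\cong\bigoplus_c\mathrm{End}\,V(\Sigma_g,c).\tag{9}$$
This is the gluing axiom for the boundary of the handlebody $\Sigma_g\times[0,1]$, and it is equivariant under the mapping class group. The boundary loop colored by $X$ acts on the summand $c$ by the ratio $S_{Xc}/S_{0c}$ of entries of the $S$-matrix.

**Proposition 5.4** *There is a nonzero representation $U$ of $\widetilde{\mathcal M}(\Sigma_g)$ such that $M\cong V_g\otimes U$, with the skein algebra acting on the first factor.*

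*Proof:* Consider a graph with a negligible coupon. Bend the edges so that the coupon becomes a morphism $f:\mathbb C\to X$, and drag it to the left part of $I$. By Lemma 5.1 a), the graph acts as $J(f\otimes1)$ for a morphism $J:X\otimes\mathcal N_g\to\mathcal N_g$ of $\mathcal Z$.

Take $x:D^{\otimes g}\to\mathcal N_g$ and $y:\mathcal N_g\to D^{\otimes g}$. Since $D$ is invertible, $yJ(1\otimes x)=f'\otimes1$ for a morphism $f':X\to\mathbb C$ of $\mathcal Z$. Lemma 5.3 gives $yJ(f\otimes x)=0$. So the graph acts by zero on $M$, and $M$ is a module over (9).

The boundary loop colored by $X$ acts on $M$ by $\omega^X_{D^{\otimes g}}$. This is the quantum dimension of $X$, because $D$ centralizes $\mathcal R$. As the $S$-matrix is invertible, only the summand of (9) with trivial color acts nontrivially. We take $U=\mathrm{Hom}_{\mathrm{Sk}}(V_g,M)$. $\Box$

### 5.4 Separating twists

**Lemma 5.5** *For each $h$ there is a linear combination $\omega$ of the $\omega^X$, $X\in\mathcal T$, such that $\theta-\omega$ is nilpotent on $\mathcal N_h$.*

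*Proof:* Say that a vector in an object of $\mathcal Z$ has weight $(\mu,a)\in A\times G$ if $G$ acts on it through $\mu$ and the half-braiding with each $\mathbb C_\nu$ multiplies it by $a(\nu)$. The weights of objects of $\mathcal R$ have the form $(\mu,K_\mu)$, and $D$ has weight $(-\tau,K_\tau)$.

By (4) and (5), a bilinear form supported in total degree $\gamma$ has weight $(-\gamma,K_{-\gamma}p^2)$. By (1), all weights of $\mathcal N_h\otimes D^{\otimes-h}$ therefore have the form $(\mu,K_\mu)$.

The Drinfeld double of $H$ has a triangular decomposition, with middle factor $\mathbb C[G\times A]$ and with local outer factors. A simple object of $\mathcal Z$ thus contains a weight vector killed by the $E_i$, and it is the unique simple quotient of the Verma module of that weight. If the weight is $(\mu,K_\mu)$, lift $\mu$ to a dominant weight. The simple object is then a subquotient of the Weyl module of highest weight $\mu$.

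On this Weyl module $\theta$ and $\omega^X$ are the usual scalars [BK2]. Since $D$ centralizes $\mathcal R$, on each composition factor of $\mathcal N_h$ we have, for some $\mu\in P$,
$$\theta=\theta_{D^{\otimes h}}\,q^{(\mu+\rho,\mu+\rho)-(\rho,\rho)},\qquad \omega^X=\sum_\nu\dim X_\nu\;q^{2(\nu,\mu+\rho)}.$$

The characters of tilting modules span the Weyl invariant part of $\mathbb C[P]$. A combination of the $\omega^X$ can therefore take arbitrary values on the finitely many Weyl orbits of points $q^{2(\cdot,\mu+\rho)}\in\mathrm{Hom}(P,\mathbb C^*)$.

It remains to see that $\theta$ depends only on this orbit. Two weights $\mu+\rho$ give the same point when they differ by $\ell\eta$, with $\eta$ in the coroot lattice. Their square lengths then differ by $2\ell(\mu+\rho,\eta)+\ell^2(\eta,\eta)$. This lies in $2\ell\mathbb Z$, because $m(\eta,\eta)$ is even and $m$ divides $\ell$. $\Box$

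**Proposition 5.6** *Lifts of separating Dehn twists act on $U$ by scalars.*

*Proof:* Every nontrivial separating curve is the image of some $\gamma_h$ under a diffeomorphism, so it suffices to treat $\gamma_h$. Let $\delta=\theta-\omega$ be the nilpotent endomorphism of $\mathcal N_h$ given by Lemma 5.5.

Take $x:D^{\otimes g}\to\mathcal N_h\otimes\mathcal N_{g-h}$ and a morphism $y$ in the opposite direction. Let $e\in\mathrm{End}_{\mathcal Z}(\mathcal N_h)$ be the right partial trace of $xy$. Then
$$\psi(p)^g\;y(\delta\otimes1)x=\mathrm{Tr}_{\mathcal N_g}\big(p\,(\delta\otimes1)\,xy\big)=\mathrm{Tr}_{\mathcal N_h}(p\,\delta e).$$
Being natural, $\delta$ commutes with $e$. Being $H$-linear, it commutes with $p$. Hence $p\,\delta e$ is nilpotent and its trace is zero.

This shows that $\delta\otimes1$ vanishes on $M$. By Lemma 5.1 c), the Dehn twist or its inverse acts on $M=V_g\otimes U$ as an element of the skein algebra, that is, on the first factor only. It therefore acts on $U$ by a scalar. $\Box$

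### 5.5 Proof of Theorem 3.6

Let $g\geq3$, and let $U_0\subset U$ be an irreducible subrepresentation, with image $\Pi\subset GL(U_0)$. The group $\mathcal M(\Sigma_g)$ is perfect, and the kernel of the central extension acts by roots of unity. So $\det U_0$ has finite order, and $\Pi$ contains only finitely many scalars.

Let $\Pi_T\subset\Pi$ be the normal subgroup formed by the images of lifts of elements of the Torelli group. By Johnson's theorem [Jo], the quotient of the Torelli group by the subgroup generated by separating twists is $\bigwedge^3H_1(\Sigma_g;\mathbb Z)$. By Proposition 5.6, $\Pi_T$ modulo scalars is an equivariant quotient $B$ of this module. In particular $\Pi_T$ is nilpotent.

The Zariski closure of $\Pi$ is reductive, since $U_0$ is irreducible. The identity component of the closure of $\Pi_T$ is connected, solvable and normal, so it is central in the identity component of the closure of $\Pi$. Thus a finite index subgroup of $\Pi$ centralizes a finite index subgroup of $\Pi_T$.

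It follows that a finite index subgroup of $Sp_{2g}(\mathbb Z)$ acts trivially on $B\otimes\mathbb Q$. By Zariski density the whole symplectic group acts trivially. But $-1$ acts by $-1$. Hence $B$ is finite, and so is $\Pi_T$.

Choose a torsion-free subgroup of finite index in $\Pi$. Its preimage in $\widetilde{\mathcal M}(\Sigma_g)$ acts on $U_0$ through a finite index subgroup of $Sp_{2g}(\mathbb Z)$. By [BMS, §16], every representation of such a group agrees with an algebraic representation of $Sp_{2g}$ on a subgroup of finite index. Since $V_g\otimes U_0\subset M$ and $M$ is a subquotient of $\mathcal N_g$, the theorem follows. $\Box$

### 5.6 Proof of Theorems 3.1 and 3.2

Let $g\geq3$. By Theorems 3.5 and 3.6, $V_g\otimes U_0$ is homological. The algebraic representation $U_0^*$ is contained in a sum of tensor powers of $H^1(\Sigma_g)$, so it is homological as well. By Lemma 2.2, so is
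$$V_g\subset V_g\otimes U_0\otimes U_0^*.$$

Now let $\Sigma$ be any surface with nonempty boundary, and assume $V(\Sigma,\underline c)\neq0$. Double $\Sigma$, add three handles to the mirror half, and remove a disk from that half. This embeds $\Sigma$ in some $\Sigma_g$ with $g\geq3$. By the gluing axiom, $V_g$ contains the tensor product of $V(\Sigma,\underline c)$ with the space of the complementary surface. The latter is nonzero, since it contains $V(\Sigma,\underline c)^*$. On a finite index subgroup of $\mathcal M(\Sigma)$, the representation $V(\Sigma,\underline c)$ is therefore contained in the restriction of $V_g$. Lemma 2.2 b) proves Theorem 3.1.

The quantum representations are unitary, hence semisimple, so Lemma 2.4 gives Theorem 3.2 for $n\geq1$.

For $n=0$, let $S$ be a smooth variety, finite étale over the moduli stack, on which the local system is defined. Let $S_1\to S$ be the space of nonzero tangent vectors to the fibers of the universal curve. The pullback to $S_1$ is the local system with one point of trivial color. It is therefore a summand of the cohomology of a smooth projective family over a dense open subset of $S_1$. That open set contains a locally closed subvariety which is finite étale over a dense open subset of $S$. Restricting the family to this subvariety completes the proof. $\Box$

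We close by noting that the relevant number of points is explicit. If $r$ is large, the action of $G$ distinguishes all degrees in $(H^*)^{\otimes2g}$, so $M$ is a subquotient of the summand of degree $g\tau$. By (3), this summand is detected by configurations of $N=g\cdot\mathrm{ht}(\tau)$ points, where $\mathrm{ht}$ denotes the height. For $SU(2)$ at level $k$ and $g\geq3$, the representation $V_g\otimes U_0$ thus occurs in the homology of the configuration space of $g(k+1)$ points.
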